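\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\bbp}{{\mathbb P}}
\newcommand{\bba}{{\mathbb A}}
\newcommand{\Fl}{{\mathbb F}_\ell}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\dt}{\operatorname{dt}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}
\title{\bf Weak Hironaka Theorem up to a Bounded Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Whether every projective variety in characteristic $p$ has a smooth projective model is among the oldest open questions of algebraic geometry.

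In characteristic zero such a model is supplied by H.~Hironaka's theorem \cite{h}. F.~Bogomolov and T.~Pantev \cite{bp}, and D.~Abramovich and A.J.~de Jong \cite{adj}, obtained one by fibering the variety in curves. In characteristic $p$ the answer is positive for threefolds \cite{cp}. Recently A.~Perry and S.~Schreieder \cite{ps} sketched a proof for $p$ large with respect to the dimension.

For arbitrary $p$, de Jong \cite[Theorem 7.3]{dj} showed that every variety is birational, up to a purely inseparable map, to the quotient of a smooth variety by a finite group $G$. This group is built from the monodromy of families of curves of uncontrolled genus, so its size depends on the variety. O.~Gabber \cite{it} and M.~Temkin \cite{t} restricted the primes which divide the degree of a smooth alteration. Their alterations are not Galois, and they give no bound on the degree.

We show here that, in every characteristic, the order of $G$ can be bounded in terms of the dimension alone. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and all valuations are trivial on $k$.

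\begin{thm}\label{main}
For all $d,n\ge 1$ there is an integer $N=N(d,n)$, independent of $k$ and $p$, with the following property. Let $X$ be a projective variety of dimension $d$ over $k$, let $Z\subset X$ be a proper closed subset, and let $L/k(X)$ be a Galois extension of degree at most $n$. Then there exist a smooth projective variety $Y$, a group $G$ of order at most $N$ acting faithfully on $Y$, and a $G$-invariant alteration $f:Y\to X$ such that
\begin{itemize}
\item[\rm (i)] $k(Y)^G$ is purely inseparable over $k(X)$, and equals $k(X)$ if $p>N$;
\item[\rm (ii)] $f^{-1}(Z)$ is a strict normal crossings divisor;
\item[\rm (iii)] $L$ embeds in $k(Y)$ over $k(X)$.
\end{itemize}
\end{thm}

The case of interest is $n=1$; the field $L$ serves the induction on $d$. The proof has three parts. In section~2 we find a fibration in curves whose genus is enormous, but whose monodromy has bounded inertia at every valuation of the base. To do so we project repeatedly from bad points and keep track of the Euler characteristic of a curve section. In section~3 we show that bounded inertia, tame or wild, can be killed at all valuations at once by an extension of bounded degree. In section~4 we apply the induction hypothesis to this extension and resolve the resulting family of stable curves.

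\begin{rem}
The theorem falls short of resolution in small characteristic. The quotient $Y/G$ may be singular, and the inseparable degree in (i) is not bounded. For $p>N$ the action is tame, so $Y/G$ can be resolved \cite[Exp.~VIII]{it}, and one recovers the large characteristic result of \cite{ps} over $k$. Abramovich and F.~Oort \cite{ao} asked whether smooth purely inseparable alterations always exist. In each dimension their question is now reduced to quotients of smooth varieties, for finitely many pairs $(p,G)$.
\end{rem}

\begin{rem}
Projection from singular points is G.~Albanese's method \cite{al}, which S.~Abhyankar \cite{ab} used for threefolds. Classically it bounds multiplicities, whereas here it bounds vanishing cycles. Killing ramification in bounded degree was studied for tame cohomology classes by D.~Saltman \cite{sal} and A.~Pirutka \cite{pi}. Section~4 is de Jong's inductive step.
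\end{rem}

\section{The map to $\bbp^{d-1}$}

Put $\ell=3$ if $p\ne3$, and $\ell=5$ if $p=3$. Let $K$ be a function field of dimension $d\ge2$ over $k$. Let $L/K$ be Galois of degree at most $n$, and let $t_1,\dots,t_d\in K^\times$. Put $c=n\,(d+3)!$. This section is devoted to the following statement.

\begin{theo}\label{fib}
There exist a subfield $K_0=k(\bbp^{d-1})\subset K$ and a finite set $S$ of closed points on the regular projective $K_0$-curve $C$ with function field $L$, such that
\begin{itemize}
\item[\rm (i)] $C$ is geometrically integral; $S$ is stable under $\Gal(L/K)$, has at least three geometric points, and contains the zeros and poles of the $t_i$;
\item[\rm (ii)] the inertia group of every valuation of $K_0$ acts on $H^1_c((C\setminus S)_{\overline K_0},\Fl)$ through a group whose order is at most a constant $c_1(d,n)$;
\item[\rm (iii)] if $p>c$, then $C$ is smooth and $S$ is \'etale over $K_0$.
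\end{itemize}
\end{theo}

\noindent{\bf Proof.} All sheaves are constructible $\Fl$-sheaves. For a sheaf $\cH$ on a smooth curve, let $\dt_y\cH$ be the generic rank plus the Swan conductor at $y$, and put $a_y(\cH)=\dt_y\cH-\dim\cH_y$. We use four known results.

\medskip
(A) {\em Singular support} \cite{be}, \cite[\S4]{s1}. To a sheaf $\cF$ on a smooth variety $P$ is attached a closed conical subset $SS\subset T^*P$ of dimension at most $\dim P$, lying over the closure of the support. It has the following property. Let $P\leftarrow\cZ\to T$ be smooth morphisms, and suppose that no nonzero covector of $SS$ vanishes on the tangent space of a fiber of $\cZ\to T$. Then $\cZ\to T$ is universally locally acyclic for the pullback of $\cF$.

(B) {\em Nearby cycles over a general base} (Deligne; see \cite{or} and \cite[Proposition 2.8]{s1}). Let $\cZ\to T$ be universally locally acyclic for $\cF$ outside a closed subset $\cN$ which is quasi-finite over $T$. Then the nearby and vanishing cycle complexes $\Psi,\Phi$ are constructible and commute with base change. For $y\in\cZ_s$ and specializations $s\leftarrow t\leftarrow u$ in $T$ there is a distinguished triangle
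\begin{equation}\label{tri}
\Psi_{y\leftarrow t}\longrightarrow\Psi_{y\leftarrow u}\longrightarrow\bigoplus_{y'}\Phi_{y'\leftarrow u},
\end{equation}
where $y'$ runs over the points of $\cN$ above $t$ in the strict localization at $y$.

(C) {\em Deligne's formula} \cite[Th\'eor\`eme 5.1.1]{la}. Let $\cH$ be a sheaf on the strict localization of a smooth relative curve over a trait, at a closed point $0$ of the special fiber. Suppose that $\cH$ is lisse at the generic point of that fiber. Then
\[
-\chi(\Psi_0\cH)=\sum_y a_y(\cH)-\dt_0(\cH|_{\text{special fiber}}),
\]
where the sum is over the geometric generic fiber. The reference treats extensions by zero of lisse sheaves, and the general case follows by additivity.

(D) {\em Generic conductors} \cite[\S3, Corollary 3.9]{s2}. Let $\cH$ be lisse outside a smooth irreducible divisor $E$ of a smooth variety. After removing a proper closed subset of $E$, there is an integer which bounds $\dt(\cH|_\gamma)$ from above for all smooth curve germs $\gamma$ transverse to $E$. Equality holds whenever the point and tangent direction of $\gamma$ lie in a certain dense open set of pairs (point of $E$, direction).

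\medskip
Fix a normal affine model $\operatorname{Spec}A$ of $K$ with $t_i\in A^\times$. Call a finite dimensional subspace $V\subset K$ {\em birational} if the ratios of its elements generate $K$. Such a subspace defines a model $X_V$ in the projective space $P_V$ on which $V$ is the space of linear forms. Let $\nu:Y_V\to P_V$ be the normalization of $X_V$ in $L$. Let $j:Y_V^\circ\to Y_V$ be the open set where all elements of $A$ are regular. Its complement, the {\em boundary}, is a nonempty divisor. Put
\[
\cF=\nu_*j_!\Fl,\qquad \delta(V)=\deg\nu^*\cO(1),\qquad \chi(V)=-\chi_c(C_V\cap Y_V^\circ),
\]
where $C_V\subset Y_V$ is the curve cut out by $d-1$ general elements of $V$.

The curve $C_V$ is irreducible by Bertini's theorem, and generically smooth because $L/K$ is separable. It is also unibranch, since the universal curve section is a vector bundle over $Y_V$ and so has normal generic fiber. In particular $\chi(V)+2\delta(V)\ge0$.

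Let $x\in X_V$ be a closed point, and assume that the hyperplane $V_x\subset V$ of forms vanishing at $x$ is birational too. Choose general $s_0\in V$ and $s_1,\dots,s_d\in V_x$. They span a general subspace of $V$. They define a linear projection $\varphi$ to $\bbp^d$ which is finite on $X_V$ and sends $x$ to the origin of the coordinates $z_i=s_i/s_0$. On an \'etale neighborhood of the origin, let $\cG$ be the direct summand of $\varphi_*\cF$ which corresponds to $x$. Let $e(x)$ be its generic rank.

The projectivization of $SS=SS(\cF)$ is a set of pairs (point, hyperplane) of dimension less than $\dim P_V$. Those pairs whose hyperplane is a combination of the $s_i$ form a set of dimension at most $d-1$. Let $\Pi\subset\bbp(T^*\bba^d)$ be its image.

Choose a reduced hypersurface germ $E=\bigcup E_h$ at the origin which contains the image of $\Pi$, the image of the boundary, and the locus over which $\varphi\nu$ is not \'etale. By (D), the conductor $a_y$ of $\cG$ on a curve crossing $E_h$ at a general point in a general direction is a constant $a_h$. Put
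\[
\alpha=\sum_h a_h\mult_0E_h .
\]

Let $g=(g_1,\dots,g_{d-1})$ be polynomials in the $z_i$ of degree at most $m$, and put $J=\det(\partial g_i/\partial z_{i'})_{i,i'<d}$. Call $g$ {\em admissible} if the germ $\Gamma=\{g=0\}$ is a union of smooth branches $\gamma_1,\dots,\gamma_M$ with the following properties: $z_d$ is a parameter on each of them, $J$ vanishes identically on none of them, and their tangent lines are not contained in the tangent cone of $E$. Deform $\Gamma$ to $\{g+\tau g'=0\}$, with $g'$ general of degree at most $m$. Let $\Psi(g)$ be the stalk at the origin of the nearby cycles of $\cG$ in this family.

\begin{lem}\label{formula}
If $g$ is admissible, then $h^0(\Psi(g))\le M e(x)$ and
\[
-\chi(\Psi(g))=\sum_{i=1}^M\bigl(\alpha-\dt(\cG|_{\gamma_i})+e(x)\operatorname{ord}(J|_{\gamma_i})\bigr).
\]
\end{lem}

\noindent{\bf Proof.} Consider the pairs (point, direction) which are killed by a covector of $\Pi$, or which lie over $E$ and are not general in the above sense. They form a set of dimension at most $2d-3$. Passing through a given pair imposes $2d-2$ conditions on a curve. So the generic curve of the deformation is smooth and avoids all these pairs.

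Near the origin this curve therefore meets $E_h$ in $M\mult_0E_h$ points, each with conductor $a_h$. The different of $z_d$ on it has degree $\sum_i\operatorname{ord}(J|_{\gamma_i})$. Apply (C) to the direct image of $\cG$ under $z_d$. The conductor of a direct image is the sum of the conductors plus the rank times the different. This gives the formula.

For the bound on $h^0$, consider the preimage of the family in $Y_V$. It is smooth at the generic points of its special fiber. After any finite base change, every local irreducible component of the total space contains a branch of the special fiber, and no two components share a branch. Thus
\begin{equation}\label{comp}
\#\{\text{connected components of a Milnor fiber}\}\le\#\{\text{branches}\}.
\end{equation}
There are at most $Me(x)$ branches above $x$. \hfill$\Box$

\medskip
A general line $\lambda$ through the origin is admissible, with $m=1$. Put
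\[
\psi(x)=\alpha-\dt(\cG|_\lambda).
\]
Nearby cycles of a sheaf on a curve live in degrees $0$ and $1$, so the lemma gives $\psi(x)\ge-e(x)$.

\begin{lem}\label{drop}
We have $\delta(V_x)=\delta(V)-e(x)$ and $\chi(V_x)\le\chi(V)-\psi(x)$.
\end{lem}

\noindent{\bf Proof.} Put $F=\nu^{-1}(x)$. The birational morphism $Y_V\setminus F\to Y_{V_x}$ is an open immersion over the complement of a subset of codimension two. So outside $F$ the fiber of $\varphi\nu$ over the origin consists of $\delta(V_x)$ points at which $\varphi\nu$ is \'etale. This gives the first equality.

For the same reason, if $C_0\subset Y_V$ is the preimage of the line $\lambda$, then $C_0\setminus F$ is an open subset of $C_{V_x}$. Hence it is unibranch, and
\[
\chi(V_x)\le-\chi_c\bigl((C_0\setminus F)\cap Y_V^\circ\bigr).
\]
Deform $\lambda$ to a general line, and take nearby cycles of $j_!\Fl$ on the preimage. By proper base change,
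\[
-\chi(V)=\chi_c\bigl((C_0\setminus F)\cap Y_V^\circ\bigr)-\psi(x)+\sum_{y\in C_0\setminus F}\chi(\Phi_y).
\]
It remains to see that $\chi(\Phi_y)\le0$. By (\ref{comp}) the Milnor fiber at $y$ is connected. If $y$ is on the boundary, then the Milnor fiber meets the boundary, because the latter is a divisor which meets $C_0$ in a finite set. In either case $h^0(\Psi_y)\le\dim(j_!\Fl)_y$, as required. \hfill$\Box$

\begin{cor}\label{alb}
There is a birational $V$ such that for every $x\in X_V$ the space $V_x$ is birational, $e(x)\le c$ and $\psi(x)\le c$.
\end{cor}

\noindent{\bf Proof.} Let $X_0$ be a normal projective model of $K$, with a very ample divisor $H$. Choose $u_0,\dots,u_{d+1}\in H^0(H)$ whose ratios generate $K$. Put $V_0=H^0(rH)$ and $h_r=\dim V_0\sim r^dH^d/d!$. A subspace of $V_0$ of codimension less than $h_{r-1}/(d+2)$ contains $su_0,\dots,su_{d+1}$ for some $s\ne0$, so it is birational.

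A general curve section of $X_0$ is smooth, with canonical degree $(d-1)r^dH^d+O(r^{d-1})$. The discriminant of the covering defined by $L$ and the image of the boundary are fixed divisors, so they have degree $O(r^{d-1})$ on this curve. The Hurwitz formula gives
\[
\Theta:=\chi(V_0)+2\delta(V_0)\le (1+o(1))\,n\,(d+1)!\,h_r .
\]
Fix $r$ so large that $\Theta/c+1<h_{r-1}/(d+2)$.

Starting from $V_0$, replace $V$ by $V_x$ as long as there is a point with $\psi(x)+2e(x)>c$. By Lemma~\ref{drop} each step lowers the nonnegative integer $\chi+2\delta$ by more than $c$. So there are at most $\Theta/c$ steps, and all the spaces which occur are birational, as are their hyperplanes. At the end $\psi(x)+2e(x)\le c$ for all $x$. Since $\psi(x)\ge-e(x)$, both bounds follow. \hfill$\Box$

\medskip
Fix such a $V$. The corollary controls the general curve through each point. A fibration also has special fibers, and we deal with these next.

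Put $m=4d+4$. Let $W$ be the space of forms of degree $m$ on $P_V$, let $T=W^{d-1}$, and let $\cZ\subset P_V\times T$ be the universal zero locus. Define the closed set
\[
\cN=\{(y,g)\in\cZ:\ y\in X_V,\ \textstyle\sum b_i\,dg_i(y)\in SS\ \text{ for some } b\ne0\}.
\]
By (A), $\cZ\to T$ is universally locally acyclic for $\cF$ outside $\cN$.

Let $\cZ^\circ\subset\cZ$ be the largest open set on which $\cN$ is quasi-finite over $T$ and the fibers of $\cZ\cap(X_V\times T)\to T$ have dimension at most one. On $\cZ^\circ$ put
\[
\mu(y,g)=h^1(\Psi_{y\leftarrow\eta})=h^1(\Phi_{y\leftarrow\eta}),
\]
where $\eta$ is the geometric generic point of $T$. This function is constructible by (B). It is upper semicontinuous by (\ref{tri}), since $H^2(\Psi_{y\leftarrow t})=0$ by base change and affine vanishing. Put $c_0=2d^2(2d+2)^{d-1}c$. Then
\[
\cB=(\cZ\setminus\cZ^\circ)\cup\{\mu>c_0\}
\]
is a closed subset of $X_V\times T$, stable under $GL_{d-1}$.

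\begin{lem}\label{test}
The image of $\cB$ in $T$ has codimension at least $d$.
\end{lem}

\noindent{\bf Proof.} Fix $x\in X_V$ and use the notation introduced above for it. For $1\le i\le d-1$ and $1\le r\le d+1$ put
\[
P_{ir}=\prod_{h=1}^{2r}\bigl(z_i-\beta_{irh}z_d-\beta'_{irh}z_d^2\bigr),
\]
with general constants $\beta_{irh},\beta'_{irh}$. Let $W_i$ be the span of $P_{i1},\dots,P_{i,d+1}$. Multiplication by $s_0^m$ embeds $W_i$ in the space $W_x$ of forms vanishing at $x$. We claim that $(x,g)\notin\cB$ whenever $g_i\in W_i\setminus0$ for all $i$.

Let $P_{ir}$ be the first polynomial which occurs in $g_i$. Substitute $z_i=z_du$. Up to a constant, $g_i/z_d^{2r}$ becomes
\[
\prod_h(u-\beta_{irh}-\beta'_{irh}z_d)+O(z_d^2).
\]
By Hensel's lemma, $g_i=0$ has the $2r$ branches $z_i=\beta_{irh}z_d+\beta'_{irh}z_d^2+O(z_d^3)$. So $g$ is admissible, with $M\le(2d+2)^{d-1}$, and $J$ has order at most $(d-1)(2d+1)$ on each branch.

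The $2$-jets of these branches belong to a finite set of general $2$-jets, independent of $g$. On the blow up of the origin, each branch $\gamma$ therefore crosses the exceptional divisor at a general point and in a general direction. By (D) we have $\dt(\cG|_\gamma)\ge\dt(\cG|_\lambda)$. Lemma~\ref{formula} now yields
\[
h^1(\Psi(g))\le M\bigl(\psi(x)+(d-1)(2d+1)e(x)+e(x)\bigr)\le c_0 .
\]

The punctured branches avoid $E$, which contains the image of $\Pi$. Hence $(x,g)\in\cZ^\circ$. No tangent of the generic curve of the deformation is killed by $\Pi$, so there is no point of $\cN$ over that curve near $x$. By (B) we get $\mu(x,g)=h^1(\Psi(g))$, and the claim follows.

The fiber $\cB_x\subset W_x^{d-1}$ is closed and stable under scaling each factor. Every subvariety of codimension at most $d$ in $\bbp(W_x)^{d-1}$ meets $\prod\bbp(W_i)\cong(\bbp^d)^{d-1}$, since the product of their classes is nonzero. So $\cB_x$ has codimension at least $d+1$ in $W_x^{d-1}$. Hence
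\[
\dim\cB\le d+\dim T-(d-1)-(d+1)=\dim T-d. \qquad\Box
\]

\begin{lem}\label{few}
For $1\le r\le d$, the set of $g\in T$ over which $\cN$ has at least $r$ points has codimension at least $r$.
\end{lem}

\noindent{\bf Proof.} Put $v=\dim P_V$. The $1$-jets of tuples $g$ at a given point form a space of dimension $(d-1)(v+1)$. The jets which satisfy the condition defining $\cN$, at all points together, form a set of dimension at most
\[
(d-2)+v+(d-2)v=(d-1)(v+1)-1 .
\]
The three terms count the choice of $[b]$, of the covector in $SS$, and of the remaining differentials. Since $m\ge2d-1$, forms of degree $m$ have independent $1$-jets at any $d$ points. The lemma follows. \hfill$\Box$

\medskip
We now complete the proof of Theorem~\ref{fib}. Choose general $f_1,\dots,f_d\in W$ and let $K_0\subset K$ be generated by their ratios. The fibers of the rational map $(f_1:\dots:f_d)$ are cut out by the hyperplanes in the span of the $f_i$. These form a family of dimension $d-1$. By the last two lemmas every fiber avoids $\cB$ and contains at most $d-1$ points of $\cN$. The generic fiber avoids $\cN$.

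The common zeros of the $f_i$ on $Y_V$ are smooth points at which the $f_i$ are parameters. Blowing them up gives a normal variety over $\bbp^{d-1}$ with generic fiber $C$. The exceptional divisors give smooth rational points of $C$, so $C$ is geometrically integral. Let $S$ be the intersection of $C$ with the boundary. It has at least $m^{d-1}$ geometric points, and (i) holds.

Put $H=H^1_c((C\setminus S)_{\overline K_0},\Fl)$. This is $H^1$ of $\cF$ on the geometric generic fiber. Let $b\in\bbp^{d-1}$ be a closed point. By (B), the cokernel of the specialization map from $H^1$ of the fiber over $b$ to $H$ embeds in the sum of the groups $H^1(\Phi)$ at the points of $\cN$. So the absolute Galois group of the fraction field of $\cO^{sh}_b$ fixes a subspace of $H$ of codimension at most $a=(d-1)c_0$.

The inertia group of any valuation of $K_0$ is conjugate into one of these Galois groups: take $b$ in the closure of the center. Its image $I\subset GL(H)$ is therefore an extension of a subgroup of $GL_a(\Fl)$ by an elementary abelian $\ell$-group. Hence the wild subgroup of $I$ embeds in $GL_a(\Fl)$. The tame quotient of $I$ is abelian of exponent dividing $\ell\,|GL_a(\Fl)|$. It needs at most $d-1$ generators, because the value group has rational rank at most $d-1$. This proves (ii).

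Finally let $p>c$. The restriction of $\nu$ to any prime divisor has inseparable degree at most $\max e(x)\le c$, so it is separable. Thus a general curve section meets the boundary and the ramification locus of $\nu$ transversally, at smooth points of $Y_V$. It is smooth there, and it is smooth elsewhere by Bertini's theorem. This proves (iii). \hfill$\Box$

\section{The covering of the base}

In this section valuations have arbitrary rank and are written multiplicatively. A finite Galois extension is {\em unramified} at a valuation if its inertia groups there are trivial. We use two standard facts. First, inertia groups can only shrink when the base field is enlarged. Second, if $w$ is composed of $u$ and a valuation $\bar w$ of the residue field, and the extension is unramified at $u$, then its inertia at $w$ is the inertia of the residue extension at $\bar w$. We then say that $w$ {\em refines} $u$.

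\begin{theo}\label{kill}
For all $d\ge0$ and $c\ge1$ there is an integer $B(d,c)$ with the following property. Let $K/k$ have transcendence degree at most $d$. Let $M/K$ be a finite Galois extension all of whose inertia groups have order at most $c$. Then there is a Galois extension $E/K$ of degree at most $B(d,c)$ such that $ME/E$ is unramified at every valuation.
\end{theo}

\noindent{\bf Proof.} We use induction on $d$, the case $d=0$ being trivial.

We may assume that $K$ is finitely generated. Indeed, $\sigma\in\Gal(M/K)$ lies outside the inertia group of a valuation $w$ of $M$ exactly when $|f|_w\le1\le|\sigma f-f|_w$ for some $f\in M$. For fixed $f$ this is an open condition on the quasi-compact space of valuations. So finitely many elements $f$ witness the hypothesis. Replace $M$ by a finitely generated Galois-stable subfield which contains them and on which the group acts faithfully. By induction we may also assume that the transcendence degree is $d$.

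Choose a smooth affine model $\operatorname{Spec}A$ of $K$ whose normalization in $M$ is \'etale. Choose $a_1,\dots,a_d\in A$ with $A$ finite over $k[a_1,\dots,a_d]$. The extension is unramified at every $w$ for which all $|a_i|_w\le1$. It therefore suffices to treat, for each $a\in\{a_1,\dots,a_d\}$, the valuations with
\[
|a|_w=\max_i|a_i|_w>1,
\]
and then to take the compositum of the $d$ fields obtained. Fix $a$, and consider only such $w$ from now on.

Let $\Sigma$ be the compact space of real multiplicative seminorms $x$ on $A$ which are trivial on $k$ and satisfy $|a|_x=\max|a_i|_x=2$. Each $w$ defines a point $x(w)\in\Sigma$ by
\[
|f|_{x(w)}=\inf\{2^\rho:\ \rho\in{\mathbb Q},\ |f|_w\le|a|_w^\rho\}.
\]
A strict inequality $|f|<|f'|$ at $x(w)$ implies the same inequality at $w$. For $x\in\Sigma$, let $\kappa$ be the fraction field of $A/\ker x$. Let $M_x/\kappa$ be the residue extension of our \'etale covering. Put $D=(c\,B(d-1,c))!$.

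\begin{lem}\label{point}
For every $x\in\Sigma$ there is a monic $P_x\in A[T]$ of degree $D$, separable over $\kappa$, with the following property. For each root $\theta\in\bar\kappa$, the extension $M_x(\theta)/\kappa(\theta)$ is unramified at every valuation whose restriction to $\kappa$ refines $x$.
\end{lem}

\noindent{\bf Proof.} Since $A$ is regular, there is a valuation of $K$ with center $\ker x$ and residue field $\kappa$. Composing with it shows that all inertia groups of $M_x/\kappa$ have order at most $c$.

Let $\kappa^h$ be the henselization at $x$. The inertia subgroup of its absolute Galois group has a complement (\cite{kpr}; see also \cite[Chapter 22]{ef}). Multiply this complement by the part of the inertia which fixes $M_x$. The fixed field $F_1$ of the product has degree at most $c$ over $\kappa^h$, and $M_xF_1/F_1$ is unramified at $x$.

The residue field of $F_1$ has transcendence degree less than $d$, because $x$ is nontrivial. The residue extension of $M_xF_1/F_1$ has inertia groups of order at most $c$. Apply the induction hypothesis to it, and lift the result to an unramified extension $F/F_1$. Then $[F:\kappa^h]\le cB(d-1,c)$, and $M_xF/F$ is unramified at every refinement of $x$.

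As $x$ has rank one, $\kappa$ is dense in $\kappa^h$. By Krasner's lemma $F=\kappa^h[T]/(P)$ for a monic separable $P\in\kappa[T]$. The roots of $P$ have the required property. So do the roots of a product of $D/\deg P$ translates of $P$ by general elements of $k$. Rescale $T$ to clear denominators, and lift this product to $A[T]$. \hfill$\Box$

\begin{lem}\label{near}
For every $x\in\Sigma$ there are an open neighborhood $U_x$ and an integer $r_x$ with the following property. Let $x(w)\in U_x$. Let $Q\in K[T]$ have degree at most $D$, and suppose that all coefficients of $Q-P_x$ have $w$-value at most $|a|_w^{-r_x}$. Then $Q$ is separable of degree $D$, and for each root $\theta$ of $Q$ the extension $M(\theta)/K(\theta)$ is unramified above $w$.
\end{lem}

\noindent{\bf Proof.} The discriminant of $P_x$ is bounded away from zero near $x$. This gives the first assertion for small $U_x$ and large $r_x$.

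Suppose the second assertion fails. For each pair $(U,r)$ choose a counterexample, consisting of $w,Q,\theta$ and an extension of $w$ to $K(\theta)$. Take the ultraproduct $\Omega$ of these valued fields, along an ultrafilter for which $U$ shrinks to $x$ and $r\to\infty$. Keep the letters $w,Q,\theta$ for the resulting objects over $\Omega$.

The elements of $\Omega$ bounded by some power of $|a|_w$ form a valuation ring $\cO$. It contains $A$, and its maximal ideal meets $A$ in $\ker x$. In particular the covering is unramified at $\cO$. The valuation $w$ induces a valuation $\bar w$ on the residue field of $\cO$, and the restriction of $\bar w$ to $\kappa$ refines $x$.

The polynomial $Q$ lies in $\cO[T]$ and reduces to $P_x$. So $\theta\in\cO$, and the residue field contains a root of $P_x$. By Lemma~\ref{point} the residue extension is unramified at $\bar w$. Thus $M\otimes_K\Omega$ is unramified at $w$. Equivalently, it has a basis which spans an order with unit discriminant over the valuation ring of $w$. The same then holds in almost all factors of the ultraproduct, a contradiction. \hfill$\Box$

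\medskip
Finitely many $U_x$ cover $\Sigma$, but their number is not bounded. The next lemma provides a substitute for a partition of unity, with which we merge the $P_x$ into $d$ polynomials.

\begin{lem}\label{part}
There are $\lambda_1,\dots,\lambda_s\in A$ without common zero on $\Sigma$, and points $x_1,\dots,x_s\in\Sigma$, such that
\begin{itemize}
\item[\rm (a)] if $|\lambda_i|_y=\max_h|\lambda_h|_y$, then $y\in U_{x_i}$;
\item[\rm (b)] at each $y\in\Sigma$ the maximum is attained by at most $d$ indices.
\end{itemize}
\end{lem}

\noindent{\bf Proof.} For (a) we use Tate's refinement by a Laurent covering. By compactness there are finitely many pairs $(u_h,v_h)$ in $A$, with one member of each pair a power of $a$, and finitely many sets of indices $I$, with two properties. The sets $\{|u_h|<|v_h|,\ h\in I\}$ cover $\Sigma$, and each set $\{|u_h|\le|v_h|,\ h\in I\}$ lies in some $U_x$.

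Take for the $\lambda_i$ all nonzero products with one factor from each pair. A product which is maximal somewhere contains the factors $v_h$, $h\in I$, for some $I$. Wherever it is maximal we then have $|u_h|\le|v_h|$ for $h\in I$. This gives (a).

Now replace $\lambda_i$ by $\lambda_i^qa^{q\epsilon_i}$, where the $\epsilon_i$ are small positive rational numbers with common denominator $q$. By compactness (a) persists. Suppose that $d+1$ indices, say $1,\dots,d+1$, attain the maximum at $y$. For the original functions this means $|\lambda_i/\lambda_{d+1}|_y=2^{\epsilon_{d+1}-\epsilon_i}$.

These $d$ ratios and $a$ satisfy a fixed nonzero polynomial relation over $k$. Two monomials of the relation must have the same value at $y$. This puts $(\epsilon_i)$ on one of finitely many hyperplanes, which we can avoid. \hfill$\Box$

\medskip
For a nonempty set of indices $I$ put $\lambda_I=\prod_{i\in I}\lambda_i$, and let $x_I$ be one of the points $x_i$, $i\in I$. By Lemma~\ref{part} the open sets
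\[
\{y\in U_{x_I}:\ |\lambda_i|_y>|\lambda_h|_y\ \text{ for all } i\in I,\ h\notin I\},\qquad |I|\le d,
\]
intersected with $\{|\lambda_I|\ne0\}$, cover $\Sigma$. Shrink them to compact sets $\Sigma_I$ which still cover. On $\Sigma_I$ we have $|\lambda_{I'}|<|\lambda_I|$ for every other set $I'$ of the same cardinality. For $1\le j\le d$ put
\[
Q_j=\sum_{|I|=j}\lambda_I^{R}\,P_{x_I}.
\]
Take $R$ large. Then for every $I$ and every $w$ with $x(w)\in\Sigma_I$, the polynomial $Q_{|I|}/\lambda_I^R$ satisfies the hypothesis of Lemma~\ref{near} at $x_I$.

Consequently the splitting field of those $Q_j$ which are separable of degree $D$ kills the ramification at all our valuations $w$. Its degree is at most $(D!)^d$. So we can take $B(d,c)=(D!)^{d^2}$. \hfill$\Box$

\section{The induction step}

We now prove Theorem~\ref{main}. For $d=1$ take the smooth curve with function field $L$, so that $N(1,n)=n$.

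Let $d\ge2$ and $K=k(X)$. After blowing up $Z$ we may assume that it is the support of a Cartier divisor. As in \cite[\S2]{bp}, choose a finite morphism $(1:t_1:\dots:t_d):X\to\bbp^d$ which maps $Z$ into the hyperplane at infinity. Apply Theorem~\ref{fib} to obtain $K_0$, $C$ and $S$. Put
\[
n'=B(d-1,c_1(d,n)),\qquad N(d,n)=\max\{\,n\,N(d-1,n'),\ n\,(d+3)!\,\}.
\]

There is a finite purely inseparable extension $K_1/K_0$ over which the normalization of $C$ is smooth and the reduced preimage of $S$ is \'etale. If $p>N(d,n)$ we take $K_1=K_0$. Denote the new pair again by $(C,S)$. The group $\Gal(L/K)$ acts faithfully on $C$, and the quotient has function field $KK_1$. The Galois module $H=H^1_c((C\setminus S)_{\overline K_1},\Fl)$ and the inertia groups are unchanged.

\begin{theo}\label{step}
There exist a smooth projective variety $B$ with $k(B)$ finite over $K_1$, a group $G_B$ of order at most $N(d-1,n')$ acting faithfully on $B$, and a $G_B$-stable strict normal crossings divisor $\Delta\subset B$, such that
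\begin{itemize}
\item[\rm (i)] $k(B)^{G_B}$ is purely inseparable over $K_1$, and equals $K_1$ if $p>N(d,n)$;
\item[\rm (ii)] $(C,S)_{k(B)}$ extends to a stable curve $\pi:{\mathcal C}\to B$ with a marking divisor ${\mathcal S}$ \'etale over $B$, and $G=\Gal(L/K)\times G_B$ acts on $({\mathcal C},{\mathcal S})$;
\item[\rm (iii)] $\pi$ is smooth over $B\setminus\Delta$, and the $t_i$ are units outside ${\mathcal S}\cup\pi^{-1}(\Delta)$.
\end{itemize}
\end{theo}

\noindent{\bf Proof.} Let $M/K_1$ be the Galois extension cut out by $H$. There is an exact sequence
\[
0\longrightarrow \Fl^{S(\overline K_1)}/\Fl\longrightarrow H\longrightarrow H^1(C_{\overline K_1},\Fl)\longrightarrow0 .
\]
Since $S$ has at least three geometric points, all of them are rational over $M$, and $C_M$ has a level $\ell$ structure. The moduli space of pointed curves with such a structure has a projective compactification which carries a stable pointed curve \cite[2.24]{dj}. Hence there is a normal projective model $B_M$ of $M$, with an action of $\Gal(M/K_1)$, over which $(C,S)_M$ extends to a stable pointed curve.

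Put $B_0=B_M/\Gal(M/K_1)$. Choose a proper closed subset $Z_0\subset B_0$ containing the images of the singular fibers and of the vertical components of the divisors of the $t_i$.

By Theorems~\ref{fib} and~\ref{kill} there is a Galois extension $E/K_1$ of degree at most $n'$ such that $ME/E$ is everywhere unramified. Apply Theorem~\ref{main} in dimension $d-1$ to $(B_0,Z_0,E)$. This gives $B$ and $G_B$ satisfying (i). Let $\Delta$ be the preimage of $Z_0$.

Let $B'$ be the normalization of $B$ in $Mk(B)$. It is \'etale over $B$ by the purity of the branch locus. It maps to $B_M$, because $B_M$ is finite over $B_0$. So $(C,S)$ has a stable model over $B'$.

The scheme of isomorphisms between two stable pointed curves is finite. Over a normal base, every isomorphism of their generic fibers therefore extends uniquely. This provides a descent datum for $B'\to B$ on the curve and on the union of its marked sections. The datum is effective, since the log canonical bundle is relatively ample. We obtain $({\mathcal C},{\mathcal S})$ over $B$, and the same uniqueness extends the action of $G$ from the generic fiber. Property (iii) holds by the choice of $Z_0$. \hfill$\Box$

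\medskip
The group $G$ has order at most $N(d,n)$. It acts faithfully on $k({\mathcal C})=L\,k(B)$, and its field of invariants is $K\,k(B)^{G_B}$. This field is purely inseparable over $K$, and equals $K$ if $p>N(d,n)$.

At a node of a fiber, ${\mathcal C}$ is given \'etale locally by $uv=b$, where $b$ is a monomial in the local equations of $\Delta$. So ${\mathcal C}$ is toroidal with boundary ${\mathcal S}\cup\pi^{-1}(\Delta)$. By (iii) the $G$-invariant fractional ideal $(1,t_1,\dots,t_d)$ is locally monomial. Take its normalized blow up, apply the functorial resolution of toroidal varieties \cite[Exp.~VIII, \S3.4]{it}, and make the boundary strict by a barycentric subdivision. All these operations are projective and $G$-equivariant.

The result is a smooth projective $G$-variety $Y$ with an invariant morphism $(1:t_1:\dots:t_d)$ to $\bbp^d$. Since $Y$ is normal and $X$ is finite over $\bbp^d$, this morphism lifts to $f:Y\to X$. The set $f^{-1}(Z)$ is a divisor contained in the boundary, so it has strict normal crossings. Theorem~\ref{main} is proved. \hfill$\Box$

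\end{document}
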